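\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\pp}{\partial}
\newcommand{\nn}{\nabla}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\UU}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\vv}{\mathsf v}
\newcommand{\ww}{\mathsf w}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Bubble towers without a limiting profile]{Bubble towers without a limiting profile in the energy critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the energy critical heat equation $u_t=\Delta u+|u|^{\frac4{n-2}}u$ in $\R^n$. Global solutions bounded in the energy space are known to split, along sequences of times, into sums of rescaled steady states. We prove that in every sufficiently large dimension these steady states can depend on the sequence. Thus soliton resolution with time-independent profiles is false. Given any $m$, we find an initial condition of size $O(|x|^{-m})$ whose solution is a tower of sign-changing bubbles at one point. The innermost bubble runs, periodically in $\log t$, through a continuum of steady states that are not related by translations, dilations or rotations. The tower acts as an amplifier: each bubble sits on the nodal set of the previous one and passes a very small oscillation down to the smallest scale.
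\end{abstract}

\maketitle

\section{Introduction}

We study the behavior as $t\to+\infty$ of global solutions of
\begin{equation}\label{F}
u_t=\Delta u+f(u)\quad\hbox{in }\R^n\times(t_0,\infty),\qquad u(\cdot,t_0)=u_0,
\end{equation}
where $f(u)=|u|^{p-1}u$ and $p=\frac{n+2}{n-2}$. We write $k=\frac{n-2}2$, so that $p=1+\frac2k$. The equation is the $L^2$-gradient flow of $\int e[u]$, where $e[u]=\frac12|\nn u|^2-\frac1{p+1}|u|^{p+1}$. A \emph{steady state} is a nonzero solution $W\in\dot H^1(\R^n)$ of $\Delta W+f(W)=0$. Two steady states are \emph{similar} if they differ by a translation, a dilation $W\mapsto\mu^{-k}W(\cdot/\mu)$, an orthogonal map and possibly a sign.

Let $u$ be global and bounded in $\dot H^1$. Every sequence of times tending to infinity has a subsequence along which
\begin{equation}\label{PP}
u(x,t)=\sum_{i=1}^I\mu_i(t)^{-k}\,W_i\Big(\frac{x-x_i(t)}{\mu_i(t)}\Big)+o(1)\quad\hbox{in }\dot H^1,
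\end{equation}
where the $W_i$ are steady states and $\frac{\mu_i}{\mu_l}+\frac{\mu_l}{\mu_i}+\frac{|x_i-x_l|}{\mu_i}\to\infty$ for $i\neq l$. This was proved by Aryan \cite{A2}, after Struwe \cite{St} and Ishiwata \cite{I}. Del Pino, Musso and Wei \cite{dPMW} constructed towers of ground states for $n\ge7$, and pointed out that the $W_i$ in \eqref{PP} might depend on the sequence. The soliton resolution conjecture, in its form with fixed profiles, asserts that they do not.

\medskip
The conjecture holds for radial solutions \cite{A1} and for nonnegative ones \cite{A2}. For $n\ge7$ the known results point to rigidity. Solutions that stay near a ground state converge \cite{CMR}. Radial multi-bubble solutions have the signs and rates found in \cite{dPMW}, by the classification of Kim and Merle \cite{KM1}. Universal rates also hold for large classes of nonradial configurations of ground states \cite{KM2}. The reason is that the tail of a finite energy datum acts on a bubble of unit size with a force $O(t^{-(n-2)/4})$, which is integrable when $n\ge7$.

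We show that the conjecture is nevertheless false in high dimensions, and that no algebraic decay of the initial condition restores it.

\begin{theorem}\label{teo1}
There is $n_0$ such that the following holds for all $n\ge n_0$ and $m>0$. There exist $J\ge2$, $t_0>0$ and $u_0\in C^2(\R^n)$ with
$$|u_0(x)|+|\nn u_0(x)|\le C(1+|x|)^{-m}$$
such that the solution of \eqref{F} is global, is bounded in $\dot H^1$, and satisfies
\begin{equation}\label{forma}
u(x,t)=\sum_{j=1}^{J-1}\nu_j^{-k}Q\Big(\frac x{\nu_j}\Big)+\nu_J^{-k}\,W_{\log t}\Big(\frac x{\nu_J}\Big)+o(1)\quad\hbox{in }\dot H^1
\end{equation}
as $t\to+\infty$. Here $Q$ is a sign-changing steady state,
\begin{equation}\label{rates}
\nu_j(t)=c_jt^{-\alpha_j},\qquad c_j>0,\qquad \alpha_j=\frac12\Big(\frac n{n-4}\Big)^{j-1}-\frac12,
\end{equation}
and $s\mapsto W_s$ is a continuous periodic curve of steady states that meets a continuum of similarity classes. Moreover, $t^{-k\alpha_J}\|u(\cdot,t)\|_{L^\infty}$ is asymptotic to a positive, nonconstant, periodic function of $\log t$.
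\end{theorem}

\begin{corollary}\label{coro1}
For this solution there is no finite list of steady states $W_i$ for which \eqref{PP} holds as $t\to+\infty$, even if each $W_i$ may be composed with a time-dependent orthogonal map and sign.
\end{corollary}

Theorem \ref{teo1} combines a parabolic and an elliptic result. Let $G\subset O(n)$ be a compact group whose fixed vectors are the multiples of $e_1$. Let $\iota\in O(n)$ be an involution that normalizes $G$, with $\iota e_1=-e_1$. Put $\Lambda Q=kQ+x\cdot\nn Q$ and $\mathcal KQ=|x|^2\pp_1Q-2x_1\Lambda Q$. We call a $G$-invariant steady state $Q$ \emph{admissible} if:
\begin{enumerate}
\item[(Q1)] $Q\circ\iota=-Q$ and $Q(x)=|x|^{-2k}Q(-x/|x|^2)$.
\item[(Q2)] The $G$-invariant kernel of $L=-\Delta-f'(Q)$ in $\dot H^1$ is spanned by $\Lambda Q$, $\pp_1Q$ and $\mathcal KQ$.
\item[(Q3)] $\kappa:=\pp_1Q(0)\ne0$, and $\nn^2Q$ is invertible wherever $Q$ and $\nn Q$ both vanish.
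\item[(Q4)] $\int(|x|^2-2x_1^2)|Q|^{p+1}\neq0$, and $|Q|$ attains its maximum at a point with $x_1\ne0$.
\end{enumerate}

\begin{theorem}\label{teo2}
Let $n\ge12$ and let $Q$ be admissible. Then the conclusion of Theorem \ref{teo1} holds for every sufficiently large $J$, with $m=2+2\alpha_J$.
\end{theorem}

\begin{theorem}\label{teo3}
An admissible steady state exists in every sufficiently large dimension.
\end{theorem}

Our proof gives no explicit value of $n_0$, and it does not settle the dimensions $7\le n<n_0$. The states $W_s$ are all conformally equivalent to $Q$, so uniqueness of the profiles modulo the full conformal group is not contradicted.

\medskip
The mechanism is the following. A tail of size $|x|^{-2-2\alpha}$ can displace the largest bubble only by $t^{-\alpha}$. In our tower, however, each bubble sits on the nodal hypersurface of the previous one. When that hypersurface moves, the next bubble is dragged by a comparable distance. The displacement therefore travels down the tower with its decay rate unchanged, while the scales decrease very fast. At the level $J$ where $\alpha_J=\alpha$ it is as large as the bubble itself, and it changes the shape of that bubble. Since $\alpha_J\to\infty$, a taller tower needs a weaker tail.

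\medskip
Nonuniqueness of bubbles through winding was found by Topping \cite{T} for the harmonic map flow. Oscillations driven by slowly decaying tails go back to Pol\'a\v cik and Yanagida \cite{PY}; Harada \cite{H} obtained an oscillating scale for \eqref{F} with $n=6$. Closest to this paper is the work of Chen, Holmer and Shen \cite{CHS1,CHS2} on the three-dimensional quintic wave equation. They disprove resolution with fixed profiles by letting radiation push a single bubble in a conformal direction. They also build two-bubble towers, with fixed profiles, at nodal points. Inversion at a nodal point is used in \cite{SWY} as well. The new element here is the transmission of a perturbation through a tall tower.

The steady states of Theorem \ref{teo3} are of the type introduced by Ding \cite{D}; see also \cite{FP}. Nondegeneracy is understood as in \cite{DKM,MW}. For large odd $n$, where the equation reduces to an ODE, nondegeneracy is due to Neves and Pistoia \cite{NP}. For even $n$ the problem has two variables and an additional small eigenvalue. We give a proof that covers both parities.

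\medskip
The main analytic difficulty is that the signal is far smaller than the error of the approximate tower. We separate the two by parity under $\iota$ and measure them with different weights. Since $f$ is not $C^2$, this requires estimates of Morrey type across the nodal set. The parameters and the unstable modes are then controlled by modulation and a shooting argument, in the spirit of \cite{CMR,KM2}.

In \S\ref{s2} we build the approximation, and in \S\ref{s3} we state the equations for the parameters and the remainder. The linear theory is in \S\ref{s4}. Theorem \ref{teo2} and Corollary \ref{coro1} are proved in \S\ref{s5}, using error estimates established in \S\ref{s6}. Theorem \ref{teo3} is proved in \S\ref{s7}.

Throughout, $\chi(s)$ is a smooth cut-off equal to $1$ for $s\le1$ and to $0$ for $s\ge2$, and $\jb y=(1+|y|^2)^{1/2}$.

\section{A first approximation and the ansatz}\label{s2}

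In \S\S\ref{s2}--\ref{s6} we assume $n\ge12$ and that $Q$ is admissible. All functions are $G$-invariant. The words \emph{even} and \emph{odd} refer to $\iota$. We write
$$\bar h=-h\circ\iota,\qquad h^e=\tfrac12(h-\bar h).$$
Thus $h^e$ is the even part of $h$, and $\bar u$ solves the equation in \eqref{F} whenever $u$ does.

\subsection{The bubbles}
For small $\sigma$ consider the steady states
$$Q_\sigma(x)=|x|^{-2k}Q(-x/|x|^2-\sigma e_1).$$
We have $Q_0=Q$ and $\pp_\sigma Q_\sigma|_{\sigma=0}=\mathcal KQ$. By elliptic regularity, $Q_\sigma$ and its Kelvin transform are locally of class $C^{3,2/k}$, jointly in $(\sigma,x)$. Taylor expansion gives
\begin{equation}\label{exp}
\begin{aligned}
Q_\sigma(x)&=\kappa x_1+O(|x|^2)&&\hbox{as }x\to0,\\
|S^{n-1}|\,Q_\sigma(x)&=\frac{M(\sigma)}{2k|x|^{2k}}+\frac{P(\sigma)x_1}{|x|^{2k+2}}+O(|x|^{-2k-2})&&\hbox{as }x\to\infty,
\end{aligned}
\end{equation}
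where
$$M(\sigma)=\int f(Q_\sigma)=-2k|S^{n-1}|Q(\sigma e_1),\quad P(\sigma)=\int x_1f(Q_\sigma)=-|S^{n-1}|\pp_1Q(\sigma e_1).$$
So $M$ is odd in $\sigma$, $P$ is even, $M'(0)\ne0$ and $\kappa P(0)<0$. By \eqref{exp} the three functions in (Q2) are linearly independent.

For $g=(\mu,\xi,\beta)$ put $\sigma=\beta/\mu$ and
$$Q[g](x)=\mu^{-k}Q_\sigma\Big(\frac{x-\xi e_1}\mu\Big),\qquad Z[g]=\pp_gQ[g],\qquad \MM(\sigma)=\int Z[g]\otimes Z[g].$$
Then $\overline{Q[g]}=Q[\bar g]$ with $\bar g=(\mu,-\xi,-\beta)$. At $g=(1,0,0)$ we write
$$Z=(Z^\mu,Z^\xi,Z^\beta)=(-\Lambda Q,-\pp_1Q,\mathcal KQ).$$
The first component is odd and the other two are even. Hence $\MM(0)$ is block diagonal, with blocks $m_0>0$ and $\MM_*=\left(\begin{smallmatrix}m_1&m_2\\m_2&m_3\end{smallmatrix}\right)>0$. Integration by parts and (Q4) give
$$m_2=\frac d{d\sigma}\Big|_0\int x_1e[Q_\sigma]=\frac1n\frac d{d\sigma}\Big|_0\int x_1|Q_\sigma|^{p+1}=-\frac1n\int(|x|^2-2x_1^2)|Q|^{p+1}\ne0.$$

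\subsection{The scales and the tail}
Define $\nu_j$ by \eqref{rates} for $0\le j\le J$, with $c_0=c_1=1$. For $j\ge2$ we determine $c_j>0$ by
\begin{equation}\label{nu}
m_0\dot\nu_j=(k+1)\kappa P(0)\,\nu_j^k\nu_{j-1}^{-k-1}.
\end{equation}
We take $J$ so large that $\alpha_J\ge n^2$, and set
$$\delta=\nu_J,\qquad\rho_j=\frac\delta{\nu_j},\qquad\la_j=\frac{\nu_j}{\nu_{j-1}},\qquad\tau_j=\frac t{\nu_j^2},\qquad\bar\nu_j=\sqrt{\nu_j\nu_{j-1}}.$$
The exponents in \eqref{rates} give
\begin{equation}\label{rel}
\la_j^{k+1}\sim\tau_j^{-1}\sim\la_{j+1}^{k-1},\qquad\bar\nu_1^{\,k+1}=t^{1/2}.
\end{equation}

Let $\zeta(s)=\zeta_0+\ve\cos\omega s$, where $\ve$ is small and $\zeta_0=O(\ve)$ will be fixed in Lemma \ref{orbit}. There is a radial solution $\psi$ of the heat equation for $t>0$ such that
\begin{equation}\label{psi}
\psi(0,t)=\frac\delta t\,\zeta(\log t),\qquad|\nn^i\psi|\lesssim(\sqrt t+|x|)^{-2-2\alpha_J-i}.
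\end{equation}
Indeed, $\int e^{ix\cdot\eta-t|\eta|^2}|\eta|^{2z-n}d\eta$ equals $\frac12|S^{n-1}|\Gamma(z)t^{-z}$ at $x=0$. It obeys the bounds in \eqref{psi} when $\operatorname{Re}z=1+\alpha_J$, by dyadic decomposition in $\eta$. We combine the values $z=1+\alpha_J$ and $z=1+\alpha_J\pm i\omega$.

\subsection{The ansatz}
Write $Q_j=Q[g_j(t)]$, $Z_j=Z[g_j(t)]$, $\sigma_j=\beta_j/\mu_j$ and $\chi_0=\chi(|x|/\sqrt t)$. We look for a solution of the form
\begin{equation}\label{ansatz}
u=\chi_0\sum_{j=1}^JQ_j+\psi+\vp.
\end{equation}
Fix $\Xi=(\Xi^\mu,\Xi^\xi,\Xi^\beta)$ in $C_c^\infty(\R^n\setminus\{0\})$, dual to $Z$ in $L^2$ and with the same parities. We determine the parameters by
\begin{equation}\label{orth}
\int\vp(x,t)\,\Xi(x/\nu_j)\,dx=0,\qquad j=1,\ldots,J.
\end{equation}
Their sizes and velocities are measured by
$$Y=\Big(\frac{\mu_j}{\nu_j}-1,\frac{\xi_j}\delta,\frac{\beta_j}\delta\Big)_{j=1}^J,\qquad\vv=t\sum_j\Big(\frac{|\dot\mu_j|}{\nu_j}+\frac{|\dot\xi_j|+|\dot\beta_j|}\delta\Big).$$
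Note that $\sigma_j\to0$ for $j<J$ when $Y$ is bounded, while $\sigma_J$ need not converge.

Let $\Omega_0=\{|x|\ge\bar\nu_1\}$ and $\Omega_j=\{\bar\nu_{j+1}\le|x|<\bar\nu_j\}$ for $1\le j\le J$, with $\bar\nu_{J+1}=0$. Put
$$r=\max(|x|,\delta),\qquad d=\min(r,\sqrt t),\qquad D=\min_{1\le j\le J}\max\Big(\frac r{\nu_j},\frac{\nu_j}r\Big).$$
Fix an irrational $b\in(0,1/k)$, let $N=2\alpha_J+3$, and define the weights
$$w=\frac{r^{2-k}D^{k-2-b}}{t\,\jb{r/\bar\nu_1}^k\jb{r/\sqrt t}^N},\qquad w_e=\frac{\delta\,r^{1-k}D^{k-1-b}}{t\,\jb{r/\sqrt t}^N}.$$
On $\Omega_j$, $j\ge1$, in terms of $y=r/\nu_j$, they read
\begin{equation}\label{wj}
\begin{aligned}
\nu_j^kw&\sim\tau_j^{-1}y^{-b},&w_e&\sim\rho_jw&&\hbox{for }1\le y\le\la_j^{-1/2},\\
\nu_j^kw&\sim\tau_j^{-1}y^{4+b-2k},&w_e&\sim\rho_jy^{-2}w&&\hbox{for }\la_{j+1}^{1/2}\le y\le1.
\end{aligned}
\end{equation}
The second range is absent when $j=J$. At each time we use the norms
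$$\|\vp\|=\sup_x\Big(\frac{|\vp|}w+\frac{|\vp^e|}{w_e}\Big),\qquad\|\vp\|_\flat=\sup_xD^{-2}\Big(\frac{|\vp|}w+\frac{|\vp^e|}{w_e}\Big).$$
Some source terms concentrate near the nodal set. For these we write $h\preceq\ww$ if
$$\int_{B(x,\varrho)}|h|\le\varrho^n\Big(\frac{d(x)}\varrho\Big)^{2-\frac2k}\ww(x)\qquad\hbox{for all $x$ and }0<\varrho\le\frac{d(x)}8.$$
For the weights used below, $|h|\le\ww$ implies $h\preceq C\ww$.

\section{The equations for the parameters and the remainder}\label{s3}

\subsection{The reduced system}
Define the interaction terms
$$\mathcal W_1=\psi(0,t)\mu_1^kM(\sigma_1),\qquad\mathcal W_j=\frac{\kappa\mu_j^k}{\mu_{j-1}^{k+1}}\big[\mu_jP(\sigma_j)+(\xi_j-\xi_{j-1})M(\sigma_j)\big]$$
for $2\le j\le J$, and $\mathcal W_{J+1}=0$. The parameters will approximately solve
\begin{equation}\label{red}
\MM(\sigma_j)\dot g_j=\mathcal F_j:=\pp_{g_j}\mathcal W_j+(0,\pp_{\xi_j}\mathcal W_{j+1},0).
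\end{equation}
Let a prime denote $d/ds$, where $s=\log t$. We write \eqref{red} in terms of $Y$. For $j=J$ the equations are autonomous. For $j<J$ we expand in $\sigma_j=O(\rho_j)$, using the parities of $M$, $P$ and $\MM$. The result is
$$Y'=\mathcal G(Y,\zeta(s))+O(t^{-c}),$$
where $c>0$, $\mathcal G$ is $C^1$ near the origin and $\mathcal G(0,0)=0$. Put $\mathbf B=\pp_Y\mathcal G(0,0)$ and $\mathbf F=\pp_\zeta\mathcal G(0,0)$.

The limiting equations for $\mu_1,\ldots,\mu_{J-1}$ are $\dot\mu_1=0$ and \eqref{nu}. They involve no other variable. By parity, $\mathbf B$ does not couple the scales to the remaining variables. Its block for the scales is triangular, with diagonal entries $-(k-1)\alpha_j$. Before division by $\delta$, the other block and the forcing read
\begin{equation}\label{lin}
\MM_*\begin{pmatrix}\xi_j'\\\beta_j'\end{pmatrix}=\begin{pmatrix}\kappa_1\alpha_j\beta_j+\kappa_0\alpha_{j+1}\beta_{j+1}\\\kappa_2\alpha_j\beta_j-\kappa_0\alpha_j(\xi_j-\xi_{j-1})\end{pmatrix}+\mathbf 1_{j=1}\begin{pmatrix}0\\M'(0)\,\delta\zeta\end{pmatrix},
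\end{equation}
with $\beta_{J+1}=0$ and $\alpha_1=0$. Here we used that, by \eqref{nu},
$$t\kappa\nu_j^{k-1}\nu_{j-1}^{-k-1}=-\frac{\alpha_jm_0}{(k+1)P(0)}\qquad(j\ge2).$$
The constants $\kappa_0,\kappa_1,\kappa_2$ depend only on $Q$, and $\kappa_0=\frac{m_0M'(0)}{(k+1)P(0)}\ne0$.

The next lemma says that the signal reaches the bottom of the tower.

\begin{lemma}\label{orbit}
Let $J$ be large and $\omega>\|\mathbf B\|$. For small $\ve$ there are $\zeta_0=O(\ve)$ and a $\frac{2\pi}\omega$-periodic solution $Y_\ve=O(\ve)$ of $Y'=\mathcal G(Y,\zeta_0+\ve\cos\omega s)$ along which $\mu_j=\nu_j$ for $j<J$, $\mu_J=\nu_J(1+o(\ve))$, and
\begin{equation}\label{sig}
\sigma_J=\ve\big(\sigma^0+\sigma^1\cos(\omega s+s_0)\big)+o(\ve),\qquad\sigma^1\ne0.
\end{equation}
\end{lemma}

\begin{proof}
We set $\mu_j=\nu_j$ for $j<J$ and discard these variables. We claim that $(Y,\zeta_0)\mapsto Y'-\mathbf BY-\zeta_0\mathbf F$ maps onto the continuous periodic functions. Since $\omega>\|\mathbf B\|$, only the constant Fourier mode is in question. The equation for $\mu_J$ has the nonzero coefficient $-(k-1)\alpha_J$, so it suffices to consider \eqref{lin} with $d/ds$ replaced by $-\alpha_J$.

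Let $(\xi_j^*,\beta_j^*)$ be a left null vector of this system that annihilates the forcing, so that $\beta_1^*=0$. Suppose $\beta_j^*=\xi_{j-1}^*=0$ for some $j<J$, with $\xi_0^*=0$. The coefficient of $\beta_j$ gives $(m_2\alpha_J+\kappa_1\alpha_j)\xi_j^*=0$. We have
\begin{equation}\label{nonres}
m_2\alpha_J+\kappa_1\alpha_j\ne0\qquad\hbox{for all }j<J
\end{equation}
once $J$ is large. Indeed, $m_2\ne0$. The ratio $\alpha_j/\alpha_J$ is less than $(\frac n{n-4})^{j-J}$, and it is strictly increasing in $J$ when $J-j$ is fixed. So it takes a given nonzero value for only finitely many pairs $j<J$. Thus $\xi_j^*=0$, and the coefficient of $\xi_j$ gives $\beta_{j+1}^*=0$. Finally the coefficient of $\xi_J$ gives $\xi_J^*=0$. The claim follows.

The implicit function theorem now gives a $C^1$ curve $\ve\mapsto(Y_\ve,\zeta_0)$ through the origin. Its derivative at $\ve=0$ has no $\mu_J$ component, and it equals a constant plus $\operatorname{Re}\big(e^{i\omega s}(i\omega-\mathbf B)^{-1}\mathbf F\big)$. The vector $(i\omega-\mathbf B)^{-1}\mathbf F$ solves \eqref{lin} with $d/ds$ replaced by $z=-\alpha_J+i\omega$ and a nonzero forcing.

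Suppose that its $\beta_J$ component vanishes. The first row at level $J$ gives $\xi_J=0$, and the second gives $\xi_{J-1}=0$. The first row at level $J-1$ is then $(m_2z-\kappa_1\alpha_{J-1})\beta_{J-1}=0$. Since $z\notin\R$, we get $\beta_{J-1}=0$. Continuing, all components vanish, which contradicts the second row at level $1$.
\end{proof}

\subsection{The remainder}
Let $V=f'(Q[\nu_j,0,0])$ on $\Omega_j$ for $j\ge1$, and $V=0$ on $\Omega_0$. This function is even, and $|V|\lesssim d^{-2}D^{-2}$. Equation \eqref{F} becomes
\begin{equation}\label{eqphi}
\vp_t=\Delta\vp+V\vp+H-\chi_0\sum_j\dot g_j\cdot Z_j,
\end{equation}
where
$$H=f(u)-\chi_0\sum_jf(Q_j)-V\vp+H_0,\qquad H_0=\sum_j\big[(\Delta-\pp_t)\chi_0\,Q_j+2\nn\chi_0\cdot\nn Q_j\big].$$

Having fixed $J$ and $\omega$, we will choose large constants $A$ and $K$, then $\ve$ small, then $t_0$ large. The constants $C$, $c$ and those implicit in $\lesssim$ do not depend on these four. We write $o(1)$ for a quantity that can be made arbitrarily small, for fixed $K$, by the choice of $\ve$ and then $t_0$. Our standing assumption on an interval $[t_0,T]$ is
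\begin{equation}\label{B}
|Y|\le\ve^{1/2},\qquad\|\vp\|+\vv\le K,\qquad|\nn^i\vp(\cdot,t_0)|\le Kd^{-i}w\quad(i\le3).
\end{equation}
Let $R=t^{c_*}$ with $c_*>0$ small. Put
$$\eta_J=\chi\Big(\frac{|x|}{R\nu_J}\Big),\qquad\eta_j=\chi\Big(\frac{|x|}{R\nu_j}\Big)-\chi\Big(\frac{R|x|}{\nu_j}\Big)\quad(j<J).$$
The following two propositions are proved in \S\ref{s6}.

\begin{prop}\label{perr}
Under \eqref{B} we have
\begin{equation}\label{H}
|H|\le C\frac w{d^2},\qquad H^e\preceq C\frac{w_e}{d^2},\qquad|\nn\vp|\le CK\frac wd,
\end{equation}
\begin{equation}\label{gZ}
|\chi_0\,\dot g_j\cdot Z_j|\le\frac{C\vv}{D^2}\frac w{d^2},\qquad|\chi_0(\dot g_j\cdot Z_j)^e|\le\frac{C\vv}{D^2}\frac{w_e}{d^2}.
\end{equation}
Moreover, on the support of $\eta_j$, with $Z$ evaluated at $x/\nu_j$,
\begin{equation}\label{gZloc}
\begin{aligned}
t\nu_j^k\sum_i\dot g_i\cdot Z_i&=\frac t{\nu_j}\,\dot g_j\cdot Z+o(1)\vv,\\
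\frac{t\nu_j^k}{\rho_j}\sum_i(\dot g_i\cdot Z_i)^e&=\frac t\delta\,(\dot\xi_jZ^\xi+\dot\beta_jZ^\beta)+o(1)\vv.
\end{aligned}
\end{equation}
\end{prop}

\begin{prop}\label{pmod}
Let $\hat g_j=g_j+\MM(\sigma_j)^{-1}\int\vp Z_j\eta_j$, and define $\hat Y$ from the $\hat g_j$ as $Y$ is defined from the $g_j$. There is $\varkappa>0$, independent of $A$, $K$, $\ve$ and $t_0$, such that under \eqref{B}
$$|\hat Y-Y|+|\hat Y'-\mathcal G(\hat Y,\zeta)|\le C_K\,t^{-\varkappa}.$$
\end{prop}

\section{The linear outer and inner problems}\label{s4}

\subsection{The linear outer problem}
At the parabolic scale $w_e\sim t^{-\gamma_e}$, where $\gamma_e=1+\alpha_J+\frac b2$. This decay is faster than that of the heat kernel, so finitely many moments must be controlled. Note that $2\gamma_e$ is not an integer.

\begin{lemma}\label{outer}
Let $\ww$ be $w$ or $w_e$. Let $\phi_t=\Delta\phi+h$ in $\R^n\times[t_0,T]$, with $\phi/\ww$ bounded, $h\preceq\ww/d^2$ and $|\phi(\cdot,t_0)|\le\ww$. If $\ww=w_e$, assume also that
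$$\Big|\int\phi\,x^\alpha dx\Big|\le t^{\frac{n+|\alpha|}2-\gamma_e}\qquad\hbox{for }|\alpha|<2\gamma_e-n.$$
Then $|\phi|\le C\ww$, with $C$ independent of $t_0$ and $T$.
\end{lemma}

\begin{proof}
Fix a small $\theta>0$. On $[\theta t,t]$ the weights are comparable, with constants depending on $\theta$, to their values at time $t$. We freeze them there and regard them as functions of $|x|$.

For $\delta\le|x|\le\sqrt t$, the weight $\ww$ is piecewise comparable to powers $r^{-\beta}$ with $b\le\beta\le n-4-b$. For larger $|x|$ it is comparable to a single power. Consequently
$$e^{s\Delta}(\ww d^{-i})(x)\lesssim(\ww d^{-i})(|x|+\sqrt s)\qquad\hbox{for }0\le i\le2,\quad s\le2t.$$
Averaging $|h|$ over balls of radius $\min(\sqrt s,d/8)$, we obtain
$$e^{s\Delta}|h|\lesssim\big(\ww d^{-2}+s^{\frac1k-1}\ww d^{-\frac2k}\big)(|x|+\sqrt s).$$
Since $r^b\ww$ is essentially decreasing, the integral of the right side over $0<s<t$ is at most $C\ww(x)$. So the source contributes at most $C_\theta\ww$ over $[\theta t,t]$. If $\theta t\le t_0$, the initial condition does the same, and we are done.

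Otherwise we must estimate $e^{(1-\theta)t\Delta}\phi(\theta t)$. Let $\gamma$ and $N'$ be such that $\ww\sim t^{-\gamma}(|x|/\sqrt t)^{-N'}$ for $|x|\ge\sqrt t$. Let $i_0\ge0$ be the least integer greater than $2\gamma-n$. For $\ww=w$ we have $2\gamma<k+3<n$, so $i_0=0$. For $\ww=w_e$ we have $N'=2\gamma_e+1$. In both cases $N'>n+i_0>2\gamma$.

Scale to $t=1$, and put $S=\sup|\phi|/\ww$ and $\phi_1=\phi(\theta t)$. Then
$$\int|\phi_1||y|^{i_0}dy\lesssim\theta^{\frac{n+i_0}2-\gamma}S,\qquad|\phi_1(y)|\lesssim\theta^{\frac{N'}2-\gamma}S|y|^{-N'}\quad(|y|\ge1).$$
Subtract from the heat kernel its Taylor polynomial in $y$ of degree $i_0-1$. By the moment bounds, the polynomial contributes at most $C_\theta e^{-c|x|^2}$. The remainder is $O(|y|^{i_0}e^{-c|x|^2})$ if $|x|\le2$ or $|y|\le|x|/2$. On the remaining set we estimate the kernel and the polynomial separately, using the second and the first of the two bounds above. The total is at most $(C_\theta+C\theta^cS)\jb x^{-N'}$. Hence $S\le C_\theta+C\theta^cS$, and we choose $\theta$ small.
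\end{proof}

\subsection{The linear inner problem}
Since $|f'(Q)|\lesssim\jb y^{-4}$, the operator $L$ has finitely many negative eigenvalues $-E_l$ on $G$-invariant $L^2$ functions. We choose orthonormal eigenfunctions $\Psi_l$, each even or odd. They decay exponentially.

\begin{lemma}\label{inner}
Let $\phi$ solve $\phi_\tau+L\phi=\mathbf c(\tau)\cdot Z$ in $(\R^n\setminus\{0\})\times(-\infty,0]$, with $\mathbf c$ bounded and $|\phi|\lesssim|y|^{-b}+|y|^{2+b-2k}$. If $\phi(\cdot,\tau)$ is orthogonal to $\Xi$ and to all the $\Psi_l$ for every $\tau$, then $\phi=0$.
\end{lemma}

\begin{proof}
The singularity is weaker than $|y|^{2-n}$, so the equation holds across $y=0$ in the sense of distributions. Duhamel's formula from $\tau=-\infty$ gives
$$\sup_\tau|\phi|\lesssim(-\Delta)^{-1}\big(\jb y^{-4}\sup_\tau|\phi|+\jb y^{2-n}\big).$$
Finitely many iterations yield $|\phi|\lesssim\jb y^{4-n}$. Hence $\phi$ is bounded in $L^2$.

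Let $\phi^\perp$ be the projection of $\phi$ off the kernel of $L$. It lies in the spectral subspace of $(0,\infty)$, and $\phi^\perp(\tau)=e^{-sL}\phi^\perp(\tau-s)$. On that subspace $e^{-sL}\to0$ strongly as $s\to\infty$. By duality, $\phi^\perp=0$. By (Q2), $\phi(\cdot,\tau)$ is a combination of the components of $Z$. Orthogonality to $\Xi$ finishes the proof.
\end{proof}

\section{Solving the full problem}\label{s5}

\subsection{The unstable directions}
Put $\rho_{jl}=\rho_j$ if $\Psi_l$ is even, and $\rho_{jl}=1$ if it is odd. Let $\mathsf p_i$ be a basis of the even $G$-invariant polynomials of degree less than $2\gamma_e-n$, with $\mathsf p_i$ homogeneous of degree $d_i$. Define
$$a_{jl}=\frac{\tau_j\nu_j^k}{\rho_{jl}}\int(\vp\eta_j)(\nu_jy,t)\Psi_l(y)\,dy,\qquad\mathsf m_i=t^{\theta_i}\int\vp\,e^{-t\Delta}\mathsf p_i\,dx,$$
where $\theta_i=\gamma_e-\frac{n+d_i}2>0$.

\begin{lemma}\label{modes}
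Under \eqref{B},
$$\vv\le C(1+\|\vp\|_\flat),\qquad|\nu_j^2\dot a_{jl}-E_la_{jl}|\le C,\qquad|t\dot{\mathsf m}_i-\theta_i\mathsf m_i|\le C.$$
\end{lemma}

\begin{proof}
An even test function sees only the even part of \eqref{eqphi}. For that part we use the bounds involving $w_e$.

Differentiate \eqref{orth} in time. By \eqref{H}, \eqref{gZloc} and the duality of $\Xi$ and $Z$, each of $t|\dot\mu_j|/\nu_j$, $t|\dot\xi_j|/\delta$ and $t|\dot\beta_j|/\delta$ is at most $C(1+\|\vp\|_\flat)+o(1)\vv$. This gives the first bound.

Next test \eqref{eqphi} with $\eta_j\Psi_l(x/\nu_j)$. The operator $\Delta+V$ produces $E_la_{jl}$, up to a commutator with $\eta_j$. By \eqref{wj} the commutator contributes $O(KR^{-2})$. The term $H$ contributes $O(1)$, because $|y|^{b-2k}$ is integrable at $0$. The last term of \eqref{eqphi} contributes $o(1)$, by \eqref{gZloc} and $\Psi_l\perp Z$. Time derivatives of the test function and of the normalization contribute $O(K/\tau_j)$.

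Finally, $e^{-t\Delta}\mathsf p_i$ solves the backward heat equation, and
$$\int w_ed^{-2}|e^{-t\Delta}\mathsf p_i|\,dx\lesssim t^{-1-\theta_i}.$$
This integral is dominated by the region $|x|\sim\sqrt t$. So $H$ contributes $O(1)$ to the last equation. The other two source terms carry a factor $KD^{-2}$ and contribute $o(1)$.
\end{proof}

We now fix $A\ge1$ so large that $|a_{jl}|$ and $|\mathsf m_i|$ are strictly increasing whenever they are at least $A/2$.

\subsection{The a priori estimate}

\begin{prop}\label{apriori}
Given $C_0$, there are arbitrarily large $K$ with the following property for $\ve$ small and $t_0$ large. If \eqref{B} holds on $[t_0,T]$, if $|a_{jl}|,|\mathsf m_i|\le2A$ there, and if $\|\vp(\cdot,t_0)\|\le C_0A$, then $\|\vp\|+\vv\le K/2$ on $[t_0,T]$.
\end{prop}

\begin{proof}
Apply Lemma \ref{outer} to $\vp$ and to $\vp^e$. The required moments of $\vp^e$ are controlled by the $\mathsf m_i$, after averaging over $G$ and $\iota$. With Proposition \ref{perr} and Lemma \ref{modes} we get
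$$\sup_{[t_0,T]}(\|\vp\|+\vv)\le C\Big((1+C_0)A+\sup_{[t_0,T]}\|\vp\|_\flat\Big).$$

Suppose the proposition is false. Then there are solutions with $K\to\infty$ and $\sup\|\vp\|_\flat\ge cK$, and we may let $\ve\to0$ and $t_0\to\infty$ as fast as we like. Since $\|\vp\|\le K$, there are points $(x_*,t_*)$ with $D\le C$ at which $|\vp|\ge cKw$ or $|\vp^e|\ge cKw_e$. Along a subsequence these points lie in the same $\Omega_j$ and the same alternative occurs. Freeze $\nu_j,\tau_j,\rho_j$ at $t_*$, and put
$$\phi(y,\tau)=K^{-1}\tau_j\nu_j^k\,\vp(\nu_jy,t_*+\nu_j^2\tau).$$
In the second alternative, use $\vp^e/\rho_j$ in place of $\vp$.

On compact subsets of $\{y\neq0\}$, or of $\R^n$ if $j=J$, the functions $\phi$ are bounded and the source terms are bounded in the sense of $\preceq$. The integrable factor $s^{\frac1k-1}$ in the proof of Lemma \ref{outer} then gives equicontinuity. So $\phi$ converges locally uniformly, along a subsequence, to a nonzero limit.

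The contributions of $H$, of $a_{jl}$ and of the initial condition are $O((1+C_0)A/K)$ and disappear in the limit. If the initial time stays at a finite distance, we extend the limit by zero. By \eqref{wj}, \eqref{orth} and \eqref{gZloc}, the limit satisfies the hypotheses of Lemma \ref{inner}. This is a contradiction.
\end{proof}

\subsection{The choice of the initial condition}
Choose $\varkappa_1\in(0,\varkappa)$ such that $\mathbf B+\varkappa_1$ has no imaginary eigenvalue, and put $\Theta=t^{\varkappa_1}(\hat Y-Y_\ve(\log t))$. By Proposition \ref{pmod}, as long as \eqref{B} holds and $|\Theta|\le3$,
\begin{equation}\label{Theta}
\Theta'=(\mathbf B+\varkappa_1)\Theta+o(1).
\end{equation}
Split $\Theta=\Theta^u+\Theta^s$ into unstable and stable parts. We use Euclidean norms in which the linear flow strictly expands the first and strictly contracts the second.

The functions $\Xi$ and $\Psi_l$ are linearly independent, as one sees by pairing with $Z$. So there are $\tilde\Psi_l\in C_c^\infty(\R^n\setminus\{0\})$ dual to the $\Psi_l$, with the same parities, and orthogonal to $\Xi$. Take also even functions $\Pi_i\in C_c^\infty(\{1<|x|<2\})$ dual to the $e^{-\Delta}\mathsf p_i$.

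Consider the vector $\mathbf b(t)=(\Theta^u,a_{jl}/A,\mathsf m_i/A)$, with norm the maximum of the norms of these entries. For $\mathbf b^0=(\Theta^0,a^0_{jl}/A,\mathsf m^0_i/A)$ in the closed unit ball, define $u_0$ by \eqref{ansatz} at $t=t_0$, with
$$Y(t_0)=Y_\ve(\log t_0)+t_0^{-\varkappa_1}\Theta^0,$$
$$\vp(x,t_0)=\sum_{j,l}a^0_{jl}\frac{\rho_{jl}}{\tau_j\nu_j^k}\tilde\Psi_l\Big(\frac x{\nu_j}\Big)+\sum_i\mathsf m_i^0\,t_0^{-\gamma_e}\,\Pi_i\Big(\frac x{\sqrt{t_0}}\Big).$$
Then \eqref{orth} holds, $\mathbf b(t_0)=\mathbf b^0+o(1)$ and $\Theta^s(t_0)=o(1)$. Also $\|\vp(\cdot,t_0)\|\le C_0A$ and $|\nn^i\vp(\cdot,t_0)|\le C_0Ad^{-i}w$ for $i\le3$, with a fixed $C_0$. In the proof of Proposition \ref{perr} the bound on $\vv$ is used only to estimate derivatives of $\vp$, and at $t_0$ these are explicit. Hence the first part of Lemma \ref{modes} gives $\vv(t_0)\le C(1+C_0A)$. We fix a large $K$ as in Proposition \ref{apriori}, then $\ve$, then $t_0$.

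Let $u$ be the bounded local solution of \eqref{F}. The Jacobian of \eqref{orth} in the parameters is invertible, by \eqref{gZloc}. So the $g_j$ are defined, are $C^1$ in time, and depend continuously on $\mathbf b^0$, as long as \eqref{B} holds. Locally in time, Duhamel's formula gives $|u-\psi|\lesssim\jb x^{-p(N-1)}$. This decays faster than $w$ and $w_e$, since $\alpha_J\ge n^2$. Thus $\|\vp\|$ and $\vv$ are continuous in $(t,\mathbf b^0)$.

Let $T(\mathbf b^0)\ge t_0$ be the first time at which $|\mathbf b|\ge\frac12$. Up to that time, \eqref{Theta} gives $|\Theta^s|\le1$, hence $|Y|\le C\ve$, and Proposition \ref{apriori} gives $\|\vp\|+\vv\le K/2$. By continuity, \eqref{B} does not fail and the solution does not blow up before $T(\mathbf b^0)$.

Suppose that $T(\mathbf b^0)<\infty$ for every $\mathbf b^0$. By \eqref{Theta} and the choice of $A$, the norm $|\mathbf b|$ is strictly increasing at that time. So $T$ is continuous. The map $\mathbf b^0\mapsto\mathbf b(T(\mathbf b^0))$ is then continuous and has no zero in the unit ball. On the boundary $T=t_0$, and the map is the identity up to $o(1)$. This contradicts Brouwer's theorem. Hence $T(\mathbf b^0)=\infty$ for some $\mathbf b^0$.

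\subsection*{Conclusion}
The corresponding solution is global, satisfies \eqref{B} for all times, and has $Y=Y_\ve(\log t)+O(t^{-\varkappa_1})$. Its initial condition equals $\psi(\cdot,t_0)$ outside a ball, so it decays as claimed.

By \eqref{rel} and \eqref{wj} we have $r^kw\lesssim t^{-c}\jb{r/\sqrt t}^{-2}$. So \eqref{H} gives $\|\nn\vp\|_{L^2}\to0$. The functions $\psi$ and $(1-\chi_0)Q_j$ also tend to zero in $\dot H^1$. This proves \eqref{forma}, with $W_s=Q[g_J/\nu_J]$ evaluated along $Y_\ve(s)$. In particular $W_s$ is similar to $Q_{\sigma_J(s)}$.

The quantity $|\int f(W)|/\|W\|_{L^2}^k$ is invariant under similarities. For $W=Q_\sigma$ it is strictly increasing in $|\sigma|$ near $0$, because $M(0)=0\ne M'(0)$. By \eqref{sig}, the curve $W_s$ meets a continuum of similarity classes.

At a critical point of $Q$ we have $\mathcal KQ=-2kx_1Q$. The set where $|Q|$ is maximal is invariant under $\iota$. So (Q4) gives $\|Q_\sigma\|_\infty=\|Q\|_\infty+c|\sigma|+o(\sigma)$ with $c>0$. We have $\nu_J^k\|u(\cdot,t)\|_\infty-\|W_{\log t}\|_\infty\to0$. By Lemma \ref{orbit},
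$$\|W_s\|_\infty=\|Q\|_\infty+c\,\ve\,|\sigma^0+\sigma^1\cos(\omega s+s_0)|+o(\ve),$$
which is not constant. Theorem \ref{teo2} is proved. \qed

\begin{proof}[Proof of Corollary \ref{coro1}]
Fix $s$, and let $t\to\infty$ with $\log t\equiv s$ modulo $2\pi/\omega$. By \eqref{forma}, $\nu_J^ku(\nu_Jx,t)$ converges weakly to $W_s$. Suppose \eqref{PP} holds. Along a subsequence, at most one of its terms has a nonzero weak limit under this rescaling. So $W_s$ is similar to one of the $W_i$. This is impossible for infinitely many similarity classes.
\end{proof}

\section{Estimates for the error}\label{s6}

We assume \eqref{B} throughout this section.

\subsection{The nodal set}
Put $\vartheta=1-\frac1k$ and $\UU_0(y)=\min(|y|,|y|^{-2k-1})$.

\begin{lemma}\label{nodal}
There are $c,R_0>0$ with the following property. Let $y_0\ne0$. Suppose that
$$|\nn^i(v-Q)|\le c|y_0|^{-i}\UU_0(y_0)\quad\hbox{in }B(y_0,|y_0|/4)$$
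for $i=0,1$, and also for $i=2$ if $R_0^{-1}\le|y_0|\le R_0$. Then
$$\int_{B(y_0,\varrho)}|v|^{-\vartheta}\lesssim\varrho^n\Big(\frac{|y_0|}\varrho\Big)^{2\vartheta}\UU_0(y_0)^{-\vartheta}\qquad\hbox{for }\varrho\le\frac{|y_0|}8.$$
\end{lemma}

\begin{proof}
Rescale the ball to unit size and divide by $\UU_0(y_0)$. The rescalings of $Q$ form a precompact family in $C^1$. By \eqref{exp}, their limits as $y_0\to0$ or $\infty$ come from nonzero multiples of $y_1$ or $y_1|y|^{-n}$, which have only regular zeros. Near a regular zero some directional derivative of $v$ is bounded below. Integrating in that direction gives the bound $\varrho^{n-\vartheta}$.

By (Q3) there are finitely many other zeros. Near each of them $v$ has a critical point $y_*$, with $|\nn v|\sim|y-y_*|$. On a ball centered at $y$ of radius $\varrho\le c|y-y_*|$, the same argument gives $\varrho^{n-\vartheta}|y-y_*|^{-\vartheta}\lesssim\varrho^{n-2\vartheta}$. For the remaining balls we sum over dyadic annuli around $y_*$.
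\end{proof}

Define $\UU=r^{-k}D^{-k-1}$ on $\Omega_j$ for $1\le j<J$, and $\UU=r^{-k}D^{-k}$ on $\Omega_J$. From \eqref{exp}, \eqref{rel} and \eqref{wj} we have on $\Omega_j$, $j\ge1$,
\begin{equation}\label{own}
|\nn^i(Q_j-Q[\nu_j,0,0])|\lesssim\ve^{\frac12}r^{-i}\UU\ \ (i\le2),\qquad|Q_j^e|\lesssim\ve^{\frac12}\rho_jD\,\UU,\qquad w\le t^{-c}\,\UU.
\end{equation}
Put $\mathcal N(v,B)=f(v+B)-f(v)-f'(v)B$. Let $|B|_*$ denote the supremum of $|B|$ and $|\bar B|$ over $B(x,d/4)$.

\begin{lemma}\label{second}
Let $1\le j<J$. Consider a part of $\Omega_j$ where $B$ and $\bar B$ are small compared with $\UU$, in the sense of the derivative bounds of Lemma \ref{nodal}. There we have
$$f'(Q_j)-f'(\bar Q_j)\preceq C\ve^{\frac12}\rho_jD\,\UU^{p-1},$$
$$\mathcal N(Q_j,B)-\mathcal N(\bar Q_j,\bar B)\preceq C\,\UU^{p-1}\Big(\frac{|B|_*}\UU\Big)^{\frac1k}\big(|B^e|_*+\rho_jD|B|_*\big).$$
\end{lemma}

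\begin{proof}
Integrate along the segments from $\bar Q_j$ to $Q_j$ and from $\bar B$ to $B$. We have $|f''(v)|\lesssim\UU^{1/k}|v|^{-\vartheta}$ and $|\pp_B\mathcal N|\lesssim|B|^{p-1}$. Also
$$\pp_v\mathcal N=B\int_0^1\big(f''(v+sB)-f''(v)\big)ds,$$
$$|f''(v+h)-f''(v)|\lesssim|h|^{\frac1k}\big(|v|^{-\vartheta}+|v+h|^{-\vartheta}\big).$$
The last inequality follows by separating the cases $|h|\le|v|/2$ and $|h|>|v|/2$. Now apply \eqref{own} and Lemma \ref{nodal}.
\end{proof}

\subsection{Proof of Proposition \ref{perr}}

\subsubsection*{The terms $\dot g_i\cdot Z_i$}
We have $|\pp_g^lQ[g_i]|\lesssim\nu_i^{-k-l}\jb{x/\nu_i}^{-2k}$ for $l\le3$. Comparing $g_i$ with $\bar g_i$, we get
\begin{equation}\label{dtQ}
|\dot g_i\cdot Z_i|\lesssim\frac\vv t\,\nu_i^{-k}\jb{x/\nu_i}^{-2k},\qquad|(\dot g_i\cdot Z_i)^e|\lesssim\frac\vv t\,\rho_i\nu_i^{-k}\jb{x/\nu_i}^{-2k}.
\end{equation}
These are at most $C\vv t^{-1}r^{-k}D^{-k}$ and $C\vv\delta t^{-1}r^{-k-1}D^{1-k}$. Since $k\ge5$, \eqref{gZ} follows.

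On the support of $\eta_j$, the terms $i\ne j$ contribute $O(\vv t^{-c}R^C)$ to \eqref{gZloc}. For $i=j$ we replace $g_j$ by $(\nu_j,0,0)$ in $Z_j$, with an error $O(\ve^{1/2}\vv)$. This proves \eqref{gZloc} if $c_*$ is small.

\subsubsection*{The exterior region}
On $\Omega_0$ put $\UU=t^{-1/2}d^{-k}\jb{r/\sqrt t}^{1-N}$. By \eqref{rel}, the functions $u$ and $\chi_0Q_i$ are $O(\UU)$, and
$$d^2\UU^{p-1}\lesssim t^{-1/k}\jb{r/\sqrt t}^{-k-2}.$$
For $r\le2\sqrt t$ we have $|Q_i|\lesssim r^{-2k-1}$ and $|Q_i^e|\lesssim\delta r^{-2k}$. So $|Q_i|/w$ and $|Q_i^e|/w_e$ are at most $C\bar\nu_1^{\,2+b}\le Ct^{1/k}$. Also $|\psi|/w+|\psi|/w_e\lesssim t^{b/2}\jb{r/\sqrt t}^{k+2}$.

The term $H_0$ is supported where $r\sim\sqrt t$, with $|H_0|\lesssim t^{-k-3/2}$ and $|H_0^e|\lesssim\delta t^{-k-1}$. The mean value theorem now gives $|H|\lesssim w/d^2$ and $|H^e|\lesssim w_e/d^2$ on $\Omega_0$.

\subsubsection*{The neighboring bubbles}
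On $\Omega_j$, $j\ge1$, write $y=r/\nu_j$. By \eqref{exp}, \eqref{rel} and \eqref{psi},
\begin{equation}\label{nb}
\begin{aligned}
i<j:&\quad\nu_j^k|Q_i|\lesssim\tau_j^{-1}y,\qquad\nu_j^k(|Q_i^e|+|\psi|)\lesssim\rho_j\tau_j^{-1},\\
i>j:&\quad\nu_j^k|Q_i|\lesssim\la_{j+1}^{k+1}y^{-2k-1}+\rho_j\tau_j^{-1}y^{-2k},\quad\nu_j^k(|Q_i^e|+|Q_J|)\lesssim\rho_j\tau_j^{-1}y^{-2k}.
\end{aligned}
\end{equation}
The bound for $\psi$ also holds when $j=1$, and $r\nn Q_i$, $r\nn\psi$ obey the same bounds as $Q_i$, $\psi$.

On $\Omega_J$, the other bubbles and $\psi$ are $O(D^{1+b}w)$ and $O(\UU)$, and $r^2\UU^{p-1}=D^{-2}$. By \eqref{own},
\begin{equation}\label{lphi}
|(f'(Q_j)-V)\vp|+|\vp|^p=o(1)\,w/r^2\qquad\hbox{on }\Omega_j,\ j\ge1.
\end{equation}
So $|H|\lesssim w/d^2$ on $\Omega_J$. Since $w\sim w_e$ there, the bound for $H^e$ follows as well.

Now let $1\le j<J$, so that $r^2\UU^{p-1}=D^{-2-2/k}$. Put $S=\psi+\sum_{i\ne j,J}Q_i$. By \eqref{wj} and \eqref{nb}, $S$ and each of its terms satisfy
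\begin{equation}\label{S}
|S|\lesssim D^{2+b}w,\qquad|S^e|+\rho_jD|S|\lesssim D^{2+b}w_e,
\end{equation}
\begin{equation}\label{Ssmall}
|S|+r|\nn S|\lesssim\big((\la_jy^2)^{k+1}+(\la_{j+1}y^{-2})^{k+1}+t^{-c}\big)\,\UU\lesssim\UU.
\end{equation}
For \eqref{Ssmall} we used that $\rho_j\lesssim\la_{j+1}^2$ if $j+1<J$. Moreover $|Q_J|\lesssim D^{2+b}w_e\lesssim D^{2+b}w$.

The inequality $|f(v+h)-f(v)-f(h)|\lesssim|v|^{p-1}|h|$ holds for all $v$ and $h$, because $p\le2$. It gives
$$|f(u)-f(u-Q_J)-f(Q_J)|\lesssim\UU^{p-1}|Q_J|\lesssim w_e/r^2,$$
since $b<2/k$. The terms $f(Q_i)$ with $i\ne j,J$, and their even parts, are controlled by \eqref{S} and the mean value theorem. It remains to estimate
$$H_1=f(Q_j+S+\vp)-f(Q_j)-V\vp.$$
By \eqref{lphi} and \eqref{S}, $|H_1|\lesssim w/r^2$. This completes the first bound in \eqref{H}.

\subsubsection*{Derivatives of $\vp$}
The source in \eqref{eqphi} is now known to be $O(Kw/d^2)$. Interior parabolic estimates, up to the initial time, give the last bound in \eqref{H}. Where $D\le2R_0$, the rescaled solution $u$ is bounded, hence bounded in $C^{2,\alpha}$ by Schauder estimates. By interpolation, $r^2|\nn^2\vp|=o(1)\UU$ there.

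\subsubsection*{The even part of $H_1$}
Fix a large $C_1$, and consider first the zones $y\ge C_1^{-1}\la_j^{-1/2}$ and $y\le C_1\la_{j+1}^{1/2}$. There \eqref{rel} gives $|Q_j^e|\lesssim D^{2+b}w_e$, and $KD^{-2}=o(1)$. So the mean value theorem yields
$$|H_1^e|\lesssim\UU^{p-1}(|Q_j^e|+|S^e|+|\vp^e|)\lesssim w_e/r^2.$$

In the rest of $\Omega_j$, Lemma \ref{second} applies to $B=S+\vp$, by \eqref{Ssmall}. Write
$$H_1=\mathcal N(Q_j,B)+f'(Q_j)S+(f'(Q_j)-V)\vp.$$
We have $\rho_jw\lesssim w_e$, and $(|B|_*/\UU)^{1/k}=o(1)D$ by \eqref{own} and \eqref{S}. Hence
$$H_1-\bar H_1\preceq C\,\UU^{p-1}\big(D^{2+b}+o(1)D^2\big)w_e\le Cw_e/r^2.$$
The proposition is proved. \qed

\subsection{Proof of Proposition \ref{pmod}}
Fix $j$, and scale space and time so that $\nu_j=1$ at the time considered. The function $\bar u$ has the form \eqref{ansatz} with $\bar g_i$, $-\psi$ and $\bar\vp$. We say that a quantity built from $u$ is $\OO(h)$ if two conditions hold: it is at most $C_Kh$, and it differs by at most $C_K\rho_jh$ from the same quantity built from $\bar u$. This notation is multiplicative. For $j=J$ the second condition follows from the first.

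Put $S_j=\psi+\sum_{i\ne j}Q_i$. On the support of $\eta_j$,
$$\vp_t=\Delta\vp+f'(Q_j)(\vp+S_j)+\mathcal N(Q_j,S_j+\vp)-\sum_{i\ne j}f(Q_i)-\sum_i\dot g_i\cdot Z_i.$$
We multiply by $Z_j\eta_j$ and integrate. We claim that, for some $\varkappa>0$,
\begin{equation}\label{test}
\MM(\sigma_j)\dot g_j+\frac d{dt}\int\vp Z_j\eta_j=\mathcal F_j+\OO(\tau_j^{-1}t^{-\varkappa}).
\end{equation}

We have $Z_j,\pp_gZ_j=\OO(\jb x^{-2k})$, $\nn Z_j=\OO(\jb x^{-2k-1})$ and $\dot g_j=\OO(\tau_j^{-1})$. The term $\dot g_j\cdot Z_j$ therefore gives $\MM(\sigma_j)\dot g_j+\OO(\tau_j^{-1}R^{-1})$. Since $\Delta Z_j+f'(Q_j)Z_j=0$, the linear terms in $\vp$ give $\int\vp\,[\Delta,\eta_j]Z_j$. By \eqref{wj} this is $\OO(\tau_j^{-1}R^{-b})$.

On the support of $\eta_j$, the functions $\vp$, $\psi$ and $Q_i$ for $i\ne j$ are $\OO(\tau_j^{-1}R^C)$. Hence the terms $f(Q_i)$ and $\dot g_i\cdot Z_i$ for $i\neq j$, and $\vp\,\pp_t(Z_j\eta_j)$, contribute $\OO(\tau_j^{-1}t^{-c}R^C)$. The same holds for $\mathcal N$. For $j<J$ this follows from Lemma \ref{second}, and for $j=J$ from $|\mathcal N(v,B)|\lesssim|B|^p$.

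It remains to compute $\int f'(Q_j)Z_jS_j\eta_j$. Define
$$\ell=\kappa\mu_{j-1}^{-k-1}(x_1-\xi_{j-1})\quad(j\ge2),\qquad\ell=\psi(0,t)\quad(j=1),$$
$$\Phi=\frac{\mu_{j+1}^kM(\sigma_{j+1})}{2k|S^{n-1}|\,|x-\xi_je_1|^{2k}}\quad(j<J),\qquad\Phi=0\quad(j=J).$$
We use \eqref{exp} and its derivatives in the parameters. They give
$$Q_{j-1}-\ell=\OO(\tau_j^{-1}\la_jR^2)\quad(j\ge2),\qquad Q_{j+1}-\Phi=\OO(\la_{j+1}^kR^C)\quad(j<J).$$
The bubbles with $i\le j-2$ are $\OO((\nu_j/\nu_i)^{k+1}R)$. Those with $i\ge j+2$ are $\OO((\nu_i/\nu_j)^{k-1}R^C)$. By \eqref{psi}, the functions $\psi$ for $j\ge2$ and $\psi-\ell$ for $j=1$ are $O(\rho_j\tau_j^{-1}t^{-c}R^2)$. With \eqref{rel} we conclude that
$$S_j=\ell+\Phi+\OO(\tau_j^{-1}t^{-c}R^C).$$

The contribution of $\ell$ is $-\int Z_j\Delta(\ell\eta_j)$. The inner transition annulus of $\eta_j$ gives $\OO(\tau_j^{-1}R^{-1})$. On the outer one, replace $Z_j$ by the $g$-derivative of the monopole and dipole terms of $Q[g]$. The error in $Z_j$ is $\OO(R^{-2k-1-2/k})$, because the Kelvin transform of $Q[g]$ is $C^{3,2/k}$ in $(g,x)$. This error contributes $\OO(\tau_j^{-1}R^{-2/k})$. By Green's formula, the two main terms give exactly
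$$\pp_{g_j}\int f(Q_j)\,\ell=\pp_{g_j}\mathcal W_j.$$

The coefficient in $\Phi$ is $O(\rho_j\tau_j^{-1})$. So removing $\eta_j$ from its contribution costs $O(\rho_j\tau_j^{-1}R^{-2})$. What remains is
$$-\int\Phi\,\Delta Z_j=\mu_{j+1}^kM(\sigma_{j+1})\,Z_j(\xi_je_1)=(0,\pp_{\xi_j}\mathcal W_{j+1},0),$$
since $Z_j(\xi_je_1)=(0,-\kappa\mu_j^{-k-1},0)$ by \eqref{exp}. Taking $c_*$ small, we obtain \eqref{test}.

We also have $\hat g_j-g_j=\OO(\tau_j^{-1}R^C)$ and $\frac d{dt}\MM(\sigma_j)^{-1}=\OO(\tau_j^{-1})$. So \eqref{test} gives
$$\dot{\hat g}_j-\MM(\sigma_j)^{-1}\mathcal F_j=\OO(\tau_j^{-1}t^{-\varkappa}).$$
When $u$ is replaced by $\bar u$, the $\xi$ and $\beta$ components of the left side change sign. So do those of $\hat g_j-g_j$. These components therefore gain a factor $\rho_j$. In the original units, the error is $O(\nu_jt^{-1-\varkappa})$ in the equation for $\hat\mu_j$, and $O(\delta t^{-1-\varkappa})$ in those for $\hat\xi_j$ and $\hat\beta_j$. After decreasing $\varkappa$, this is the statement of the proposition. \qed

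\section{An admissible steady state}\label{s7}

We prove Theorem \ref{teo3}. The notation of this section is local, and constants are independent of $n$.

If $n=2a$, write the points of $S^n$ as $(X,Y,T)\in\R^a\times\R^a\times\R$. If $n=2a-1$, write them as $(X,Y)$; in that case the variables $T$, $t$ and $s$ below are to be omitted. We use the normalized measure on $S^n$, and put
$$z=\frac{|X|^2-|Y|^2}{|X|^2+|Y|^2},\qquad T=\tanh t.$$
Steady states correspond to solutions on $S^n$ of
\begin{equation}\label{sph}
-\Delta U=n\,g(U),\qquad g(U)=\frac k2(|U|^{2/k}-1)U.
\end{equation}
On functions of $(z,T)$,
$$\Delta=(1-T^2)\pp_T^2-nT\pp_T+\frac4{1-T^2}\big((1-z^2)\pp_z^2-az\pp_z\big).$$
Let $\mathbb L=-\Delta-ng'(U)$ be the linearized operator. For even $n$, the function $w=(\cosh t)^{-k}U$ represents $U$ on the cylinder $\R\times S^{n-1}$. For odd $n$ we put $w=U$.

\subsection{Existence and uniform bounds}
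We minimize the Sobolev quotient
$$\frac{\|\nn U\|_2^2+k(k+1)\|U\|_2^2}{\|U\|_{p+1}^2}$$
among functions of $(z,T)$ that are odd in $z$. We may assume $w\ge0$ for $z>0$. By Steiner symmetrization we may also assume that $w$ is even in $t$ and nonincreasing in $|t|$ for $z>0$. In these variables the problem is posed on $S^a$ or $\R\times S^a$, where the exponent is subcritical. Monotonicity prevents loss of mass as $|t|\to\infty$. So there is a minimizer.

A multiple $U$ of it solves \eqref{sph}, is of class $C^{3,2/k}$, and is positive for $z>0$. Comparison with $|X|^2-|Y|^2$ gives $k(k+1)\|U\|_{p+1}^{2/k}\le k(k+1)+2(n+1)$. Hence $\|U\|_{p+1}\le C$.

We use the variables $(\xi,s)$ defined by $z=\sin(\xi/\sqrt a)$ and $s=\sqrt n\,t$. Put
$$\varrho=\cos(\xi/\sqrt a),\qquad\tilde\phi=(\cosh t)^{-k}\varrho^{\frac{a-1}2}\phi.$$
In the strip $|\xi|<\frac\pi2\sqrt a$, equation \eqref{sph} becomes
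$$-\tilde U_{ss}-\tfrac{4a}n\tilde U_{\xi\xi}+\mathsf V\tilde U=0,\qquad\mathsf V=\frac k2\Big(\frac{(a-1)(a-3)}{k(k+1)\varrho^2}-\frac{|\tilde U|^{2/k}}{\varrho^{e}}\Big)-\frac{\mathbf 1_{n\,\rm odd}}{4n},$$
with $e=\frac{a-1}k\in[1,\frac32]$. Also $\int|\tilde U|^{p+1}d\xi\,ds\le C$.

On spherical harmonics of degrees $l$ in $X$ and $m$ in $Y$, the operator $\mathbb L$ corresponds to the Dirichlet operator
$$\mathsf L^{l,m}=-\pp_s^2-\tfrac{4a}n\pp_\xi^2+\mathsf V-\frac{|\tilde U|^{2/k}}{\varrho^e}+\frac2n\Big(\frac{l(l+a-2)}{1+z}+\frac{m(m+a-2)}{1-z}\Big).$$
The correspondence preserves kernels and, up to a positive factor, quadratic forms.

Maximizing in $\varrho\in(0,1]$ gives $-\mathsf V\le C(1+|\tilde U|^{1/2})$. The local boundedness theorem for subsolutions then gives $|\tilde U|\le C$. Together with monotonicity in $|s|$, it also gives $\tilde U\to0$ as $|s|\to\infty$, uniformly in $\xi$ and $n$. It follows that $\mathsf V$ and the potentials of all the $\mathsf L^{l,m}$ are bounded below by
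\begin{equation}\label{conf}
c\,\xi^2\varrho^{-2}+c\,k\,(1-|\tilde U|^{2/k})_+-C.
\end{equation}
So they exceed any given constant outside a fixed compact set, once $n$ is large. By comparison,
\begin{equation}\label{dec}
|\tilde U|\le C\varrho^2e^{-3(|\xi|+|s|)}.
\end{equation}
The same bound holds for normalized eigenfunctions with bounded eigenvalues.

The functions $g$ are uniformly H\"older continuous on bounded sets. So, by Schauder estimates, the first two derivatives of $\tilde U$ decay exponentially in the region $|\xi|+|s|\le2n^{1/10}$. At a maximum point of $\tilde U$ we have $\mathsf V\le0$, hence $\max\tilde U\ge c$.

\subsection{The limit $n\to\infty$}
We argue along an arbitrary sequence $n\to\infty$, and pass to subsequences freely. Then $U$ converges in $C^2_{loc}$, in the variables $(\xi,s)$, to a function $\Phi\not\equiv0$.

Let $n$ be even, and put $B=(1-T^2)U_T=\sqrt n\,U_s$. The function $B-kTU$ corresponds to $w_t$. It lies in the kernel of $\mathbb L$ and has one sign in $\{z>0,\,T>0\}$. Hence $\mathbb L\ge0$ on functions of $(z,T)$ that are odd in both variables. Computing $\mathbb L(TU)$, we find
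\begin{equation}\label{Beq}
(\mathbb L+2k)B=-2nTg(U).
\end{equation}
By \eqref{dec}, $\|Tg(U)\|_2\le Cn^{-1/2}$. Therefore
\begin{equation}\label{Bb}
\|B\|_{L^2(S^n)}\le Cn^{-1/2}.
\end{equation}
In particular $\Phi$ does not depend on $s$.

For both parities, then, $\Phi$ is an odd solution of
$$-2\Phi''+2\xi\Phi'=\Phi\log|\Phi|.$$
By Osgood's uniqueness theorem, $\Phi'(0)>0$ and $\Phi>0$ on $(0,\infty)$. Put $\Gamma(\Phi)=\frac12\Phi^2\log\Phi-\frac14\Phi^2$. The quantity $\Phi'^2+\Gamma(\Phi)$ is positive and nondecreasing for $\xi>0$. At a first critical point $\xi_0$ we would have $\Gamma(\Phi(\xi_0))>0$, so $\Phi(\xi_0)>1$ and $\xi_0$ would be a strict maximum. Beyond it, $\Phi'^2\ge\Gamma(\Phi(\xi_0))-\Gamma(\Phi)$ would force $\Phi$ to vanish. Hence $v:=\Phi'>0$.

Next, for $\xi>0$,
$$\big(e^{-\xi^2/2}\Phi^2(v/\Phi)'\big)'=\tfrac12e^{-\xi^2/2}\Phi v>0,$$
and the expression in parentheses tends to $0$ at infinity. So $v/\Phi$ is decreasing.

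Let $\mathcal L=-2\pp_\xi^2+2\xi\pp_\xi-1-\log|\Phi|$, acting on $L^2$ of the standard Gaussian measure. Direct computation gives
$$\mathcal Lv=-2v,\qquad\mathcal L\Phi=-\Phi,\qquad\mathcal L\big(\xi\Phi-\tfrac43v\big)=\xi\Phi-\tfrac43v.$$
These three functions have $0$, $1$ and $2$ zeros. So the three lowest eigenvalues of $\mathcal L$ are $-2$, $-1$ and $1$.

The potential of $\mathsf L^{l,m}$ converges in $L^q_{loc}$ for every finite $q$, since $|\tilde U|\ge c|\xi|$ locally. By \eqref{conf}, the eigenvalues and eigenfunctions of $\mathsf L^{l,m}$ below any fixed level converge. After conjugation by $e^{-(\xi^2+s^2)/4}$, their limits are those of
\begin{equation}\label{limop}
\mathcal L+(-\pp_s^2+s\pp_s)+l+m.
\end{equation}
The middle operator has eigenvalues $0,1,2,\ldots$, and those with even eigenfunctions are $0,2,4,\ldots$.

\subsection{The kernel}
We consider functions that are even in $s$. By \eqref{limop}, each of the modes $(1,0)$, $(0,1)$ and $(1,1)$ has a kernel of dimension at most one. We show that the other modes have none.

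Acting on $(1+z)^{l/2}(1-z)^{m/2}\phi$, the linearization at $w$ in the mode $(l,m)$ takes the form
$$B_{l,m}\phi=B_{0,0}\phi+4\big((l+m)z-l+m\big)\phi_z+(l+m)(l+m+2a-2)\phi.$$
Differentiating the equation for $w$ gives
$$B_{1,1}w_z=0,\qquad B_{2,2}w_{zz}=k(k+1)f''(w)w_z^2>0\quad\hbox{where }z>0,\ w_z\ne0.$$
The second eigenvalue of $\mathsf L^{1,1}$ tends to $1$. So $0$ is its first eigenvalue, and $w_z>0$. The first eigenvalues of $\mathsf L^{3,0}$ and $\mathsf L^{0,3}$ tend to $1$. By monotonicity in $l$ and $m$, every mode with $l+m\ge3$ is strictly positive.

In particular $\mathsf L^{2,2}>0$. The function $w_{zz}$ vanishes at $z=0$. Testing its equation with its negative part gives $w_{zz}\ge0$ for $z>0$, and $w_{zz}\not\equiv0$. Now $B_{2,0}=B_{1,1}-8\pp_z$. So the quadratic form of the mode $(2,0)$ at $\phi=w_z$ is a positive multiple of
$$-\int w_zw_{zz}(1+z)^2(1-z^2)^{\frac a2-1}=-4\int_{z>0}z\,w_zw_{zz}(1-z^2)^{\frac a2-1}<0.$$
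Thus the first eigenvalue of $\mathsf L^{2,0}$ is negative, while the second tends to $1$. The same holds for $\mathsf L^{0,2}$.

For odd $n$, the mode $(0,0)$ has no kernel, since $0$ is not an eigenvalue of $\mathcal L$. For even $n$, the operator \eqref{limop} has the null function $(s^2-1)v$, and a finer computation is needed.

Suppose that $\mathbb L\phi=0$ with $\phi=\phi(z,T)\not\equiv0$ even in $T$, along a sequence of even $n$. We may assume $\phi\to(s^2-1)v$. Put $h=T^2-\frac1{n+1}$, so that $-\Delta h=2(n+1)h$. Differentiating \eqref{sph} in $z$ gives $\mathbb LU_z=-(2nU_z+8zU_{zz})/(1-T^2)$. Hence
\begin{equation}\label{hv}
\mathbb L(hU_z)=h\Big(2U_z-\frac{2nT^2U_z+8zU_{zz}}{1-T^2}\Big)-4TB_z.
\end{equation}
Let $\mathcal R=(\mathcal L+2)^{-1}$, which is bounded and positive on odd functions. Let $F=\Phi\log|\Phi|$. By \eqref{Beq} and \eqref{Bb}, $\sqrt nB$ converges weakly to $-2s\,\mathcal RF$.

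We test $\mathbb L\phi=0$ with $n\,a^{-1/2}hU_z$, cut off at $|\xi|+|s|\sim n^{1/10}$. By \eqref{dec}, the cut-off errors tend to zero. In the last term of \eqref{hv} we integrate by parts in $\xi$. This is legitimate in the limit, because the local $L^2$ norms of $\nn\tilde\phi$ decay exponentially, by Caccioppoli's inequality. We obtain, with Gaussian scalar products,
$$0=\big\langle(s^2-1)(2v-2s^2v-8\xi v')+8s^2(\mathcal RF)',\ (s^2-1)v\big\rangle.$$
The Gaussian means of $(s^2-1)^2$, $s^2(s^2-1)^2$ and $s^2(s^2-1)$ are $2$, $10$ and $2$. Also $F=2(\xi v-v')$. Therefore
\begin{equation}\label{zero}
0=-16\|v\|^2-16\langle\xi v',v\rangle+8\langle\mathcal RF,F\rangle.
\end{equation}

We have $(\mathcal L+2)(\xi v)=2\xi v-4v'$. It follows that
$$F=\xi v+\tfrac12(\mathcal L+2)(\xi v),\qquad\langle(\mathcal L+2)(\xi v),\xi v\rangle=2\|v\|^2.$$
Integration by parts gives $2\langle\xi v',v\rangle=\|\xi v\|^2-\|v\|^2$. So the right side of \eqref{zero} equals $8\langle\mathcal R(\xi v),\xi v\rangle-4\|v\|^2$. By the Cauchy--Schwarz inequality it is at least
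$$4\,\frac{\|\xi v\|^4-\|v\|^4}{\|v\|^2}.$$
The function $\Phi$ is convex on $(0,\infty)$, because $w_{zz}\ge0$, and it is not linear. Hence $\langle\xi v',v\rangle>0$, that is, $\|\xi v\|>\|v\|$. This contradicts \eqref{zero}.

\subsection{Proof of Theorem \ref{teo3}}
Write $X=(X_1,X')$, $Y=(Y_1,Y')$ and $X_\pm=(X_1\pm Y_1)/\sqrt2$. We use the stereographic projection $x=(X_-,X',Y',T)/(1-X_+)$, and put
$$Q(x)=\big(k(k+1)\big)^{k/2}\Big(\frac2{1+|x|^2}\Big)^kU.$$
Let $G=O(a-1)\times O(a-1)$, extended by $T\mapsto-T$ when $n$ is even. Let $\iota$ be the map induced by the exchange of $X$ and $Y$.

Property (Q1) holds because $U$ is odd in $z$ and invariant under the antipodal map. In each of the modes $(1,0)$, $(0,1)$ and $(1,1)$ there is exactly one $G$-invariant spherical harmonic, up to a factor. So the $G$-invariant kernel has dimension at most three.

We have $(1-T^2)z=2X_+X_-+|X'|^2-|Y'|^2$ and $U_z>0$. Hence $\kappa\ne0$, and all zeros of $Q$ are regular, except for the two points $T=\pm1$ when $n$ is even. The three functions in (Q2) are then independent, by \eqref{exp}, and (Q2) follows.

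In a stereographic chart $(x',x'')\in\R^a\times\R^a$ centered at $T=\pm1$, the solution is positive and superharmonic in the cone $|x'|>|x''|$. By comparison it dominates a positive multiple of $|x'|^2-|x''|^2$ in that cone, near the vertex. By symmetry, its quadratic Taylor term is a multiple of this form, hence a positive one. This proves (Q3).

For (Q4), let $\mathbb E$ denote the mean with respect to $|U|^{p+1}$, which is invariant under $O(a)\times O(a)$. We have $|x|^2=\frac{1+X_+}{1-X_+}$, and $X_+$ is symmetric in law. So $\mathbb E|x|^2\ge1$. On each orbit, $X_\pm$ has the law of $c'\theta+c''\theta'$, where $c',c''\ge0$, $c'+c''\le1$, and $\theta,\theta'$ are first coordinates of uniform points of $S^{a-1}$. By convexity,
$$(\mathbb E\,x_1^2)^2\le\mathbb E\,X_-^4\ \mathbb E(1-X_+)^{-4}\le\mathbb E\,\theta^4\ \mathbb E(1-\theta)^{-4}\to0\qquad\hbox{as }n\to\infty.$$
So the integral in (Q4) is positive for large $n$.

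Finally, suppose that $|Q|$ has a maximum at a point with $x_1=0$, that is, $X_-=0$. Then $\pp_1Q=0$ forces $X_+=0$, since $U_z>0$. At such a point $|x|=1$ and the radial derivative of $U$ vanishes. So $x\cdot\nn Q=-kQ\ne0$, a contradiction. Theorem \ref{teo3} is proved, and with it Theorem \ref{teo1}. \qed

\end{document}
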